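# The Yamabe problem at critical regularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the Yamabe problem on every closed manifold of dimension $n\ge3$ for all uniformly elliptic metrics of class $W^{1,n}$. Such metrics need not be continuous. We also extend the strict inequality of Aubin and Schoen to this class. In particular, the Yamabe problem is solvable for Lipschitz metrics and for $W^{2,q}$ metrics with $q>n/2$, which answers a question of Avalos, Cogo and Royo Abrego. The threshold is sharp: solvability fails in $C^0\cap W^{k,q}$ whenever $kq<n$, and in $C^{0,\alpha}$ for every $\alpha<1$.

## 1. Introduction

Let $M$ be a closed connected smooth manifold of dimension $n\ge3$, and let $g_0$ be the unit round metric on $S^n$. Put
$$a=\tfrac{4(n-1)}{n-2},\qquad 2^*=\tfrac{2n}{n-2},\qquad Y_n=n(n-1)|S^n|^{2/n}.$$
For a metric $g$, write $\|u\|_g=\|u\|_{L^{2^*}(d\mu_g)}$ and
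$$E_g(u)=\int_M\big(a|du|_g^2+\mathrm{Scal}_g\,u^2\big)d\mu_g,\qquad Y(M,g)=\inf_{0\ne u\in H^1}\frac{E_g(u)}{\|u\|_g^2}.$$
The metric $u^{4/(n-2)}g$ has constant scalar curvature $\sigma$ when
$$E_g(u,\phi)=\sigma\int u^{2^*-1}\phi\,d\mu_g\quad\text{for all test functions }\phi.\tag{1}$$

We call a measurable metric $g$ **rough** if $g$ and $g^{-1}$ are bounded and $\nabla g\in L^n$. Its scalar curvature is a distribution [LL], and $E_g$ is a bounded quadratic form on $H^1$ (see §2).

**Previous results.** For smooth metrics, the work of Yamabe, Trudinger, Aubin [Au] and Schoen [S1] shows that $Y(M,g)$ is attained. The main point is that $Y(M,g)<Y_n$ unless $g$ is conformally round. For metrics of low regularity, (1) had been solved in the following cases:

- $g\in H^s$ with $s>n/2$, assuming $Y(M,g)\le0$ (Maxwell [Max]).
- $g\in W^{1,p}$ with $p>n$, assuming $Y(M,g)<Y_n$ (Zhang [Zh]).
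- $g\in W^{2,q}$ with $q>n$, assuming that $g$ is smooth near some point (Madani [Mad]).
- $n=3$, $M$ orientable and $g\in W^{2,q}$, assuming either $q>3$ [ACR1], or $q>2$ and Cotton tensor in $L^q$ [ACR2, Corollary 1.6].

Avalos, Cogo and Royo Abrego [ACR1] ask whether the problem is solvable for every $W^{2,q}$ metric with $q>n/2$, in every dimension. We prove more.

**Theorem A.** *Let $g$ be a rough metric on $M$.*

1. *$Y(M,g)$ is attained by a function $u$ with $u>0$ a.e. and $\log u\in W^{1,n}$. Normalized by $\|u\|_g=1$, it solves (1) with $\sigma=Y(M,g)$.*
2. *$Y(M,g)\le Y_n$. If equality holds, there is a homeomorphism $f:M\to S^n$ of class $W^{1,n}$ such that $f^*g_0=u^{4/(n-2)}g$ for a minimizer $u$.*
3. *If $g\in W^{1,p}$ with $n<p<\infty$, or $g\in W^{k,q}$ with $k\ge2$ and $n/2<q<\infty$, then $u$ is continuous, everywhere positive, and in the same Sobolev space as $g$.*

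At the endpoint $W^{1,n}$ we do not assert that $\log u$ is bounded.

**Theorem B.** *On every $M$ there are continuous metrics $g$, smooth away from one point $o$, of each of the following two kinds:*

- *(i) $g\in W^{k,q}$ for all $k,q\ge1$ with $kq<n$;*
- *(ii) $g\in C^{0,\alpha}\cap W^{1,p}$ for all $\alpha<1$ and $p<n$.*

*For these metrics $Y(M,g)=-\infty$, and no nonzero $u\ge0$ in $H^1(M)$ solves (1) on $M\setminus\{o\}$ for any $\sigma$.*

**Method.** The classical proof expands the metric and the Green function at a point. A rough metric has no pointwise Weyl tensor, and its conformal blow-up generally decays too slowly to have a mass. Our main step, Proposition 4, shows that *the assumption $Y(M,g)\ge Y_n$ itself forces the missing decay*. After a change of coordinates and conformal factor, the blow-up at almost any point has square-integrable first derivatives. This suffices to define a renormalized mass. We then show that this mass vanishes and that the blow-up is conformally Euclidean.

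We use the smooth positive mass theorem in the following form.

**(PMT)** *Suppose that a smooth complete connected scalar-flat manifold is, outside a compact set, the exterior of a ball with metric $u^{4/(n-2)}\delta$, where $u=1+m|z|^{2-n}+O(|z|^{1-n})$. Then $m\ge0$.*

This is due to Schoen and Yau for $n\le7$ [SY1, S2] and to Witten for spin manifolds [Wi]. For all $n$ we rely on Brendle and Wang [BW, Corollary 1.6]; see also [SY2]. The version in [BW] assumes positive scalar curvature, and implies ours by a small conformal perturbation.

## 2. Preliminaries

Let $X$ be a connected manifold which is either closed or *one-ended*. The latter means that, outside a compact set, $X$ is identified by a smooth chart $z$ with the exterior of a ball in $\mathbb R^n$. Fix a smooth metric $b$, equal to $\delta$ for large $|z|$. Unlabelled derivatives, norms and integrals refer to $b$. On a one-ended manifold, $\chi\in C_c^\infty(X,[0,1])$ denotes a cutoff with $1-\chi$ supported in the end.

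For functions or tensors, set
$$\mathcal H=\{\phi\in L^{2^*}:\nabla\phi\in L^2\},\qquad \mathcal W=\{\phi\in\mathcal H:\nabla\phi\in L^n\}.$$
If $X$ is closed, put $\mathcal H^+=\mathcal H=H^1$. If $X$ is one-ended, $\|\nabla\phi\|_2$ is an equivalent norm on $\mathcal H$, and $\mathcal H^+$ is the direct sum of $\mathcal H$ and $(1-\chi)\cdot\{\text{constant tensors}\}$.

A metric on $X$ is rough if $C^{-1}b\le g\le Cb$ and $\nabla g\in L^n$. It has **finite energy** if also $g-b\in\mathcal W$, which is automatic when $X$ is closed. We write $g_j\to g$ if $C$ is uniform and $g_j-g\to0$ in $\mathcal W$.

We use three standard facts.

**(F1)** If $\Theta_j\to\Theta$ in $L^2\cap L^n$ and $u_j\rightharpoonup u$ in $\mathcal H^+$, then $\Theta_ju_j\to\Theta u$ in $L^2$. To see this, approximate $\Theta$ by $C_c^\infty$ and use Hölder's inequality and Rellich's theorem.

**(F2)** $C_c^\infty$ is dense in $\mathcal H$ and in $\mathcal W$. Every finite-energy metric is a limit of smooth metrics equal to $b$ near infinity. One cuts off and mollifies; the Hardy and Poincaré inequalities control the cutoff errors.

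**(F3)** The map $w\mapsto e^w-1$ is continuous from $\mathcal W$ to $L^q$ for $2^*\le q<\infty$, to $\mathcal H$, and to $W^{1,s}_{loc}$ for $s<n$. Indeed, sum the exponential series using Trudinger's bound $\|w\|_q\le Cq^{1-1/n}\|w\|_{\mathcal W}$, and write $\nabla e^w=\nabla w+(e^w-1)\nabla w$.

**Curvature.** Let $\Gamma$ be the difference of the Levi-Civita connections of $g$ and $b$. Put $\rho=d\mu_g/d\mu_b$ and $A=\rho g^{-1}$. For a symmetric tensor $S^{ij}$ define
$$\mathcal R_\Gamma[S]=\int\big(\mathrm{Ric}^b_{ij}+\Gamma^k_{kl}\Gamma^l_{ij}-\Gamma^k_{il}\Gamma^l_{kj}\big)S^{ij}-\Gamma^k_{ij}\nabla_kS^{ij}+\Gamma^k_{kj}\nabla_iS^{ij}.\tag{2}$$
If $g$ is smooth and either $\Gamma$ or $S$ has compact support, this equals $\int\mathrm{Ric}(g)_{ij}S^{ij}$.

Let $\mathcal S$ be the Banach space of tensors with $S\in L^\infty+L^{n/(n-2)}$ and $\nabla S\in L^2+L^{n/(n-1)}$. By Hölder's inequality, multiplication $\mathcal H^+\times\mathcal H^+\to\mathcal S$ is bounded, and $\Gamma\mapsto\mathcal R_\Gamma$ is continuous from $L^2\cap L^n$ to $\mathcal S^*$.

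Following [LL], define
$$E_g(u)=a\int A(du,du)+\mathcal R_\Gamma[u^2A]=\int aA(du,du)+V(u^2)+Fu^2.\tag{3}$$
Here $V$ is a vector field linear in $\nabla g$, and $F-\mathrm{Ric}^b_{ij}A^{ij}$ is quadratic in $\nabla g$. Their coefficients are smooth functions of $g$. Thus $E_g$ is bounded on $\mathcal H$ for rough metrics, and on $\mathcal H^+$ for finite-energy metrics.

For finite-energy metrics $g_j\to g$ and $u_j\rightharpoonup u$ in $\mathcal H^+$, (F1) gives:

**(F4)** The last two terms of (3) converge, and the first is lower semicontinuous. If $u_j\to u$ strongly, then $E_{g_j}(u_j)\to E_g(u)$.

By smooth approximation, $E_g(u)$ is independent of $b$ for compactly supported $u\in H^1$. For such $u$, and $\log v\in L^\infty_{loc}\cap W^{1,n}_{loc}$, we also have $E_{v^{4/(n-2)}g}(u)=E_g(vu)$.

Put $\mathcal D_g(u)=E_g(u)-Y_n\|u\|_g^2$. The condition
$$\mathcal D_g(\phi)\ge0\quad\text{for all }\phi\in C_c^\infty\tag{Sob}$$
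is therefore conformally invariant. For a rough metric it extends by density to all $\phi\in\mathcal H$.

## 3. Regularity, and existence below the threshold

**Lemma 1.** *For each $\Lambda$ there are $\varepsilon,C>0$ with the following property. On $B_2\subset\mathbb R^n$, let $A$ be symmetric with $\Lambda^{-1}\le A\le\Lambda$ and $\|\partial A\|_n\le\varepsilon$. Assume $\kappa:=\|V\|_n+\|F\|_{n/2}\le\varepsilon$. Let $0\le u\in H^1(B_2)$, $u\not\equiv0$, satisfy*
$$\int A(du,d\phi)+V(u\phi)+Fu\phi=0\qquad(\phi\in H^1_0).$$
*Then $u>0$ a.e., $\log u\in W^{1,n}(B_1)$, and*
$$\|\partial\log u\|_{L^n(B_1)}\le C\Big(\kappa+\frac{\|\partial u\|_{L^2(B_2)}}{\|u\|_{L^2(B_1)}}\Big).$$

*Proof.* The matrix $A$ has small BMO seminorm. By [ByW], $\operatorname{div}(A\nabla\cdot):W_0^{1,s}\to W^{-1,s}$ is an isomorphism with uniformly bounded inverse, for any prescribed finite set of exponents $s\in(1,\infty)$, once $\varepsilon$ is small.

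Write $n'=n/(n-1)$. Since $L^{n/2}\subset W^{-1,n}$, the contraction principle gives $w\in W_0^{1,n}$ with $\|\partial w\|_n\le C\kappa$ and
$$\int A(dw,d\psi)-A(dw,dw)\psi+V(\psi)+F\psi=0\qquad(\psi\in W^{1,n'}_0).$$
Take $\psi=u\phi$ and subtract from the equation for $u$. This gives
$$\int A(du-u\,dw,\;d\phi-\phi\,dw)=0.$$
Put $f=e^{-w}u$ and take $\phi=e^{\pm w}\eta$ with $\eta\in C_c^\infty$. We obtain
$$\operatorname{div}(e^{2w}A\nabla f)=0,\qquad Lf:=\operatorname{div}(A\nabla f)+2A(dw,df)=0.$$

By John–Nirenberg, $e^{2w}$ is an $A_2$ weight with a uniform constant, and $f,df\in L^2(e^{2w}dx)$. The Harnack inequality for such weights [FKS] gives $f>0$ and
$$\inf_{B_1}f\ge c\sup_{B_1}f\ge c'\|u\|_{L^2(B_1)}.$$

Fix $q\in(n',2)$. The Hölder, Trudinger and Sobolev inequalities give
$$\|df\|_q\le C\|du-u\,dw\|_2\le C\big(\|du\|_{L^2(B_2)}+\kappa\|u\|_{L^2(B_1)}\big).$$
For each of finitely many $s\in[q,n]$, the operator $L:W_0^{1,s}\to W^{-1,s}$ is a small perturbation of an isomorphism, hence an isomorphism. Let $\bar f$ be the mean of $f$. If $f\in W^{1,s}$ near $\operatorname{supp}\eta$ and $s<n$, then $L(\eta(f-\bar f))\in W^{-1,s_1}$, where $s_1=\min(n,\frac{ns}{n-s})$. Finitely many iterations give $\|df\|_{L^n(B_1)}\le C\|df\|_{L^q(B_2)}$. The lemma follows from $\log u=w+\log f$. ∎

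The smallness assumptions are scale invariant, so they hold on small balls. Thus, on a connected manifold, a nonzero nonnegative weak solution of such an equation has $\log u\in W^{1,n}_{loc}$.

**Lemma 2.** *If $g$ is rough on $M$ and $Y:=Y(M,g)<Y_n$, then $Y$ is attained.*

*Proof.* We first show that
$$v_j\rightharpoonup0\text{ in }H^1\quad\Longrightarrow\quad\liminf\mathcal D_g(v_j)\ge0.\tag{4}$$
Since $g$ may be discontinuous, we localize in its values. Cover the compact subset $\{C^{-1}b\le\gamma\le Cb\}$ of the bundle of metrics by finitely many open sets $O_i$. Choose each $O_i$ to lie over a chart in which its elements are within a factor $1+\varepsilon$ of one constant matrix. Take $\zeta_i\in C_c^\infty(O_i)$ with $\sum\zeta_i^2=1$ on the compact set, and put $\eta_i=\zeta_i\circ g\in W^{1,n}\cap L^\infty$.

The sharp Euclidean Sobolev inequality, applied to each $\eta_iv_j$, gives
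$$Y_n\|v_j\|_g^2\le\sum_iY_n\|\eta_iv_j\|_g^2\le(1+C\varepsilon)\,a\int\Big(A(dv_j,dv_j)+v_j^2\sum_iA(d\eta_i,d\eta_i)\Big).$$
By (F1) and (F4), the right side is $(1+C\varepsilon)E_g(v_j)+o(1)$. This proves (4).

By (3), $Y$ is finite and a minimizing sequence with $\|u_j\|_g=1$ is bounded in $H^1$. Let $u_j\rightharpoonup u$, $t=\|u\|_g^{2^*}$ and $\theta=2/2^*$. We have $E_g(u_j)=E_g(u)+E_g(u_j-u)+o(1)$. The Brezis–Lieb lemma and (4) give $Y\ge Yt^\theta+Y_n(1-t)^\theta$. Hence
$$Y_n(1-t)^\theta\le Y(1-t^\theta)\le\max(Y,0)(1-t)^\theta.$$
So $t=1$ and $u$ is a minimizer. ∎

## 4. A deficit estimate near the round sphere

The second variation at the round sphere is classical [S2], and correcting test functions by a vector field is an idea of Brendle [Br]. We need a nonlinear estimate in a scale-invariant norm.

Let $\mathcal X^j$ be the space of tensors on $(S^n,g_0)$ whose derivatives up to order $j$ lie in the Lorentz space $L^{n,1}$. We have $\mathcal X^1\subset C^0\cap W^{1,n}$ [St]. Consequently $\mathcal X^1$ is a Banach algebra and $\mathcal X^0$ is a module over it.

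**Proposition 3.** *There are $\varepsilon_0,c,C>0$, depending only on $n$, with the following property. If $\|\gamma-g_0\|_{\mathcal X^1}\le\varepsilon\le\varepsilon_0$, there are a function $v$ and a $C^1$ diffeomorphism $\Psi$ fixing the south pole such that*
$$\|v-1\|_{\mathcal X^1}+\|\Psi-\mathrm{id}\|_{\mathcal X^2}\le C\varepsilon,$$
*and $\tilde\gamma=\Psi_*(v^{4/(n-2)}\gamma)$ satisfies*
$$\mathcal D_\gamma(v)\le-c\int_{S^n}|\nabla\tilde\gamma|^2.$$

*Proof.* **Choice of gauge.** Identify vector fields with one-forms using $g_0$. Let $\mathcal K$ be the space of conformal Killing fields, and $\Pi$ the $L^2$ projection onto $\mathcal K^\perp$. For a small vector field $Z\in\mathcal X^2\cap\mathcal K^\perp$, set
$$\Psi(x)=\frac{x+Z(x)}{|x+Z(x)|},\qquad \beta=\Psi^*g_0,\qquad v=\Big(\frac{d\mu_\beta}{d\mu_\gamma}\Big)^{1/2^*},\qquad \xi=\operatorname{div}_\beta\big(v^{4/(n-2)}\gamma\big).$$
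By the algebra property, $(Z,\gamma)\mapsto\Pi\xi\in\mathcal X^0\cap\mathcal K^\perp$ is smooth. It vanishes at $(0,g_0)$, where its derivative in $Z$ is $-P$, with
$$PZ=\operatorname{div}\big(\mathcal L_Zg_0-\tfrac2n(\operatorname{div}Z)g_0\big).$$

The operator $P$ is elliptic and self-adjoint, with kernel $\mathcal K$. Its Green operator maps $L^q$ to $W^{2,q}$ for $1<q<\infty$, and so maps $\mathcal X^0$ to $\mathcal X^2$ by real interpolation. The implicit function theorem gives $Z$ with $\|Z\|_{\mathcal X^2}\le C\varepsilon$ and $\xi\in\mathcal K$.

Write $\tilde\gamma=g_0+h$. Then $\|h\|_\infty\le C\varepsilon$, $\operatorname{div}h=\Psi_*\xi$ and $d\mu_{\tilde\gamma}=d\mu_{g_0}$. The last identity gives
$$\operatorname{tr}h=\tfrac12|h|^2+O(|h|^3),\qquad \operatorname{tr}\tilde\gamma^{-1}=n+\tfrac12|h|^2+O(|h|^3).$$
Since $\mathcal K$ is finite-dimensional, $\|\Psi_*\xi-\xi\|_2\le C\varepsilon\|\xi\|_2$. Therefore
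$$\tfrac12\|\xi\|_2^2\le\int\langle\operatorname{div}h,\xi\rangle=-\tfrac1n\int\operatorname{tr}h\,\operatorname{div}\xi\le C\|h\|_2^2\|\xi\|_2.$$
It follows that $\|\operatorname{div}h\|_2\le C\varepsilon\|h\|_2$.

**Expansion.** By smooth approximation and (F4), total scalar curvature is invariant under diffeomorphisms of class $C^1\cap W^{2,n}$. Hence
$$\mathcal D_\gamma(v)=E_{\tilde\gamma}(1)-n(n-1)|S^n|.$$
Apply (2) with $b=g_0$. Here $A=\tilde\gamma^{-1}$, $\Gamma^k_{kj}=0$ and $\nabla_kA^{ij}=-\Gamma^i_{kl}A^{lj}-\Gamma^j_{kl}A^{il}$. Thus
$$E_{\tilde\gamma}(1)=\int(n-1)\operatorname{tr}A+A^{ij}\Gamma^k_{il}\Gamma^l_{kj}.$$
The last term equals $-\frac14|\nabla h|^2+\frac12\nabla_lh_{ik}\nabla_kh_{il}+O(|h||\nabla h|^2)$. On the unit sphere, integration by parts gives
$$\int\nabla_lh_{ik}\nabla_kh_{il}=\int|\operatorname{div}h|^2-n|h|^2+(\operatorname{tr}h)^2.$$
For small $\varepsilon$ we conclude that
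$$\mathcal D_\gamma(v)=-\int\big(\tfrac14|\nabla h|^2+\tfrac12|h|^2\big)+O\big(\varepsilon\|h\|_{H^1}^2\big)\le-\tfrac18\int|\nabla h|^2.$$
Finally, compose $\Psi$ with a rotation of size $O(\varepsilon)$ so that it fixes the south pole. ∎

## 5. The sharp Sobolev inequality forces finite energy

Let $\pi:\mathbb R^n\to S^n$ be inverse stereographic projection, with $\pi(0)$ the south pole. For $R\ge1$ put
$$\pi_R(y)=\pi(y/R),\qquad \Omega_R=\frac{2R}{R^2+|y|^2},\qquad U_R=\Big(1+\frac{|y|^2}{R^2}\Big)^{-\frac{n-2}2}.$$
Then $\pi_R^*g_0=\Omega_R^2\delta$, and $b_R:=U_R^{4/(n-2)}\delta=\frac{R^2}4\pi_R^*g_0$.

**Proposition 4.** *Let $g$ be a rough metric on $M$ with $Y(M,g)\ge Y_n$. For almost every $o\in M$, the manifold $N=M\setminus\{o\}$ has a smooth chart at infinity and a function $\bar v$, with $\log\bar v\in L^\infty_{loc}\cap W^{1,n}_{loc}$, such that $\bar v^{4/(n-2)}g$ has finite energy.*

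*Proof.* **Step 1: inversion at a good point.** Work in local coordinates $x$. By Fubini's theorem, $|\partial g|^n|x-o|^{1-n}$ is integrable near $o$ for almost every $o$. Take such a point as the origin. In polar coordinates the condition reads
$$\iint\big(|\partial_rg|^n+r^{-n}|\partial_\theta g|^n\big)\,dr\,d\theta<\infty.$$
The first term shows that $g$ has a limit along almost every ray. The second shows that this limit is independent of the ray. After a linear change of coordinates, the limit is $\delta$. The one-dimensional Hardy inequality then gives $\int|g-\delta|^n|x|^{1-2n}dx<\infty$.

Put $y=x/|x|^2$. Let $g_N$ be a smooth conformal multiple of $g$ on $N$ which equals $|y|^4g$ for large $|y|$. In the coordinates $y$ we have $g_N=\delta+h$, where $h=Q(g-\delta)Q$ and $Q=I-2yy^T/|y|^2$. With $\langle y\rangle=1+|y|$, the preceding bounds become
$$\int_{|y|>L}\big(|\partial h|+|h|/\langle y\rangle\big)^n\langle y\rangle^{n-1}dy<\infty.\tag{5}$$
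In particular $g_N$ is a rough metric on $N$. It satisfies (Sob) by conformal invariance.

Let $\varepsilon>0$ be small. Cutting $h$ off on a distant dyadic annulus gives $h_1$, defined on all of $\mathbb R^n$ and equal to $h$ near infinity, for which the integral in (5) over $\mathbb R^n$ is at most $\varepsilon^{n+1}$.

**Step 2: truncation.** We use Lipschitz truncation [AF]. Let $\mathsf M$ be the Hardy–Littlewood maximal function of $|\partial h_1|$. Outside a null set,
$$|h_1(y)-h_1(y')|\le C|y-y'|\big(\mathsf M(y)+\mathsf M(y')\big).$$
So the restriction of $h_1$ to $\{\mathsf M\le1\}$ extends to a symmetric $C$-Lipschitz matrix field $h'$ on $\mathbb R^n$. Since $\mathsf M\in L^n$,
$$g':=\delta+h'\ \text{ agrees with }g_N\text{ outside a set of finite measure.}\tag{6}$$

We have $|\partial h'|\le C\min(1,\mathsf M)$ almost everywhere. The weight $\langle y\rangle^{n-1}$ belongs to the Muckenhoupt class $A_n$, so the weighted maximal inequality gives
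$$\int|\partial h'|^{n+1}\langle y\rangle^{n-1}\le C\int\mathsf M^n\langle y\rangle^{n-1}\le C\varepsilon^{n+1}.$$
Let $D_0=B_2$ and $D_k=\{2^{k-1}<|y|<2^{k+1}\}$ for $k\ge1$. With $\tau=\frac{n-2}{n+1}>0$, we obtain
$$e_k:=2^{k/(n+1)}\|\partial h'\|_{L^{n+1}(D_k)}\le C\varepsilon2^{-k\tau}.$$
Morrey's inequality gives $\operatorname{osc}_{D_k}h'\le Ce_k$. Thus $h'$ has a limit at infinity, which is zero by (5) and (6). Consequently $\sup_{D_k}|h'|\le C\varepsilon2^{-k\tau}$.

Define $\gamma_R$ on $S^n$ by $\pi_R^*\gamma_R=\Omega_R^2g'$. Uniformly in $R\ge1$, the function $\Omega_R$ is comparable to a constant on each $D_k$, and $|\partial\log\Omega_R|\le C/\langle y\rangle$. On each $D=\pi_R(D_k)$ apply
$$\|\phi1_D\|_{L^{n,1}}\le C|D|^{\frac1n-\frac1{n+1}}\|\phi\|_{L^{n+1}(D)}$$
to $\phi=|\nabla\gamma_R|$. The powers of $\Omega_R$ cancel, and we get
$$\|\gamma_R-g_0\|_{\mathcal X^1}\le C\sum_k\Big(e_k+\sup_{D_k}|h'|\Big)\le C\varepsilon\qquad\text{for all }R\ge1.$$
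Fix $\varepsilon$ small. Proposition 3 now provides $v_R$, $\Psi_R$ and $\tilde\gamma_R$. All constants below are independent of $R$.

**Step 3: a uniform energy bound.** Let $u_R=U_R\cdot(v_R\circ\pi_R)\in\mathcal H(\mathbb R^n)$. The $L^n$ norm of a gradient is conformally invariant, so
$$\tfrac12U_R\le u_R\le2,\qquad\|\partial u_R\|_n\le C.$$
Conformal covariance, together with the fact that a point has zero capacity, gives
$$\mathcal D_{g'}(u_R)=(R/2)^{n-2}\mathcal D_{\gamma_R}(v_R)\le-c\,(R/2)^{n-2}\int_{S^n}|\nabla\tilde\gamma_R|^2.$$

Transplant $u_R$ to $N$ as $\bar u_R=\chi+(1-\chi)u_R$. Weak derivatives agree almost everywhere on a set where the functions agree. By (6), the integrands (3) of $E_{g_N}(\bar u_R)$ and $E_{g'}(u_R)$ therefore agree outside fixed sets of finite measure. On those sets they are uniformly bounded in $L^{n/2}$, hence in $L^1$.

Likewise $\|\bar u_R\|_{g_N}^{2^*}-\|u_R\|_{g'}^{2^*}$ is bounded. So is the difference of the squared norms, because $2/2^*<1$. Thus (Sob) gives
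$$0\le\mathcal D_{g_N}(\bar u_R)\le\mathcal D_{g'}(u_R)+C.$$
For $T_R=\frac{R^2}4\pi_R^*\tilde\gamma_R$ we conclude that
$$\int_{\mathbb R^n}|\nabla^{b_R}T_R|_{b_R}^2\,d\mu_{b_R}=(R/2)^{n-2}\int_{S^n}|\nabla\tilde\gamma_R|^2\le C.\tag{7}$$

**Step 4: the limit $R\to\infty$.** On $B_R$ define $\psi_R=\pi_R^{-1}\circ\Psi_R\circ\pi_R$. Since $\Psi_R$ fixes the south pole, scaling gives
$$\psi_R(0)=0,\qquad |D\psi_R-I|\le\tfrac14,\qquad \|D^2\psi_R\|_{L^n(B_R)}\le C.$$
As matrix-valued functions,
$$T_R\circ\psi_R=u_R^{4/(n-2)}(D\psi_R)^{-T}g'(D\psi_R)^{-1}.$$
The $T_R$ are bounded and $b_R\to\delta$ in $C^1_{loc}$. So (7) gives
$$\limsup_{R\to\infty}\int_{B_r}|\partial(T_R\circ\psi_R)|^2\le C,$$
with $C$ independent of $r$.

Along a subsequence, $\psi_R\to\psi$ locally uniformly, while $D\psi_R\to D\psi$ and $u_R\to v$ almost everywhere. The limits satisfy $|D\psi-I|\le\frac14$, $\frac12\le v\le2$, and $D^2\psi,\partial v\in L^n(\mathbb R^n)$. By lower semicontinuity, the matrix
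$$T=v^{4/(n-2)}(D\psi)^{-T}g'(D\psi)^{-1}$$
has $\partial T\in L^2\cap L^n(\mathbb R^n)$. We make two replacements which preserve this property.

First, mollify $\psi$ on a locally finite cover, at sufficiently small scales, and patch with a partition of unity. This gives a smooth map $\varphi$ with $\varphi-\psi\in W^{2,2}\cap W^{2,n}$ and $|D\varphi-I|\le\frac12$. In particular $\varphi$ is a diffeomorphism of $\mathbb R^n$. Replacing $\psi$ by $\varphi$ changes $\partial T$ by at most
$$C|D^2(\varphi-\psi)|+C|D(\varphi-\psi)|\big(|D^2\psi|+|\partial v|+|\partial g'|\big).$$
This lies in $L^2\cap L^n$, since $D(\varphi-\psi)\in L^{2^*}\cap L^\infty$.

Second, replace $g'$ by $g_N$ on the end. The gradient stays in $L^n$ and changes only on a set of finite measure, so it stays in $L^2$.

In the smooth chart $z=\varphi(y)$, the metric $v^{4/(n-2)}g_N$ is therefore uniformly elliptic, with first derivatives in $L^2\cap L^n$. By the Sobolev inequality it differs from a constant positive matrix by an $L^{2^*}$ field. A linear change of $z$ makes this matrix $\delta$. Extending $v$ to $N$ as $\chi+(1-\chi)v$ finishes the proof. ∎

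## 6. The renormalized mass

For a finite-energy metric on a one-ended manifold $N$, define
$$\lambda(g)=\inf\{E_g(u):u\in1+\mathcal H\}.$$
The first-order expression (3) already incorporates the ADM boundary term, so the scalar curvature need not be integrable. Similar functionals were introduced by Haslhofer [Ha] and by Deruelle and Ozuch [DO].

**Proposition 5.** *If a finite-energy metric $g$ satisfies (Sob), then $\lambda(g)\ge0$.*

*Proof.* Regard $h=(1-\chi)(g-b)$ as a matrix field on $\mathbb R^n$. We claim that
$$\mathcal D_{\delta+h}(U_R)\to E_{\delta+h}(1)=\int F\qquad(R\to\infty),\tag{8}$$
where $F$ is the coefficient in (3) for $\delta+h$.

We have $\mathcal D_\delta(U_R)=0$. The linear part $\ell_R(h)$ of $h\mapsto\mathcal D_{\delta+h}(U_R)$ vanishes on $C_c^\infty$, because the round metric $b_R$ is a critical point of $\int\mathrm{Scal}\,d\mu-Y_n\mathrm{Vol}^{2/2^*}$.

For fixed $R$, the functional $\ell_R$ pairs $\partial h$ with multiples of $U_R\partial U_R\in L^2$. It pairs $h$ with terms bounded by $C(|\partial U_R|^2+U_R^{2^*})\in L^{2n/(n+2)}$. Hence $\ell_R$ is continuous on $\mathcal H$, and vanishes there.

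Now expand $A$, $V$ and $\rho$ in $h$. Also expand the power $2/2^*$ of the volume $\int U_R^{2^*}\rho$, which is comparable to $R^n$, and use Cauchy–Schwarz on its quadratic remainder. Since $\delta+h$ is uniformly elliptic, this gives
$$\Big|\mathcal D_{\delta+h}(U_R)-\int FU_R^2\Big|\le C\int|h|^2\big(|\partial U_R|^2+R^{-2}U_R^{2^*}\big)+|h||\partial h||\partial U_R|.$$
We have $|\partial U_R|+R^{-1}U_R^{2^*/2}\le C/(R+|z|)$. Hardy's inequality gives $|h|/|z|\in L^2$, and $F\in L^1$. Dominated convergence proves (8).

Let $u\in1+C_c^\infty(N)$ and $\phi_R=u\,(\chi+(1-\chi)U_R)\in\mathcal H$. Outside fixed compact sets, $(g,\phi_R)$ agrees with $(\delta+h,U_R)$. Also $U_R\to1$ in $C^1_{loc}$. Therefore
$$E_g(\phi_R)-E_{\delta+h}(U_R)\to E_g(u)-E_{\delta+h}(1).$$
The quantities $\|\phi_R\|_g^{2^*}$ and $\|U_R\|^{2^*}_{\delta+h}$ tend to infinity with bounded difference, so the difference of the squared norms tends to zero. By (8),
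$$0\le\mathcal D_g(\phi_R)\to E_g(u).$$
Such functions $u$ are dense in $1+\mathcal H$. ∎

The next result is a positive mass theorem, with rigidity, for finite-energy metrics. Lee, Litzinger and Simon [LLS] treat the same local regularity for metrics that are smooth and classically asymptotically flat outside a compact set. See [LL, GH, Le] for other distributional versions. Our metrics are rough all the way to infinity and their scalar curvature has no sign, so we give a direct proof. It adapts the Ricci deformation of Schoen and Yau and Bartnik's harmonic coordinate argument [Ba].

**Theorem 6.** *Let $g$ have finite energy on a one-ended manifold $N$, and suppose $E_g>0$ on $\mathcal H\setminus\{0\}$. Then $\lambda(g)$ has a unique minimizer $u$, $\log u\in\mathcal W$, and $\lambda(g)\le0$. If $\lambda(g)=0$, there is a quasiconformal homeomorphism $x:N\to\mathbb R^n$ with $x^*\delta=u^{4/(n-2)}g$.*

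*Proof.* **Step 1: continuity.** Let $g_j\to g$. We claim that $E_{g_j}(\phi)\ge c\|\nabla\phi\|_2^2$ on $\mathcal H$ for large $j$. Otherwise, along a subsequence, there are $\phi_j\rightharpoonup\phi$ with $\|\nabla\phi_j\|_2=1$ and $E_{g_j}(\phi_j)\le o(1)$. By (F4), $E_g(\phi)\le0$, so $\phi=0$. The lower-order terms then tend to zero, contradicting uniform ellipticity.

The claim also applies to the constant sequence $g$. Thus unique minimizers $u_j$ and $u$ exist, and the $u_j$ are bounded in $\mathcal H^+$. They are nonnegative because $E(|u|)=E(u)$. By (F4), $\lambda(g_j)\to\lambda(g)$. Moreover
$$E_{g_j}(u-u_j)=E_{g_j}(u)-\lambda(g_j)\to0,$$
so $u_j\to u$ strongly.

**Step 2: the sign.** By (F2), we may take $g_j$ smooth and Euclidean near infinity. Then $u_j$ is smooth and positive, $u_j^{4/(n-2)}g_j$ is scalar-flat, and $u_j=1+m_j|z|^{2-n}+O(|z|^{1-n})$. Integration by parts and (PMT) give
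$$\lambda(g_j)=-a(n-2)|S^{n-1}|\,m_j\le0.$$
Hence $\lambda(g)\le0$.

**Step 3: the conformal factor.** Lemma 1 gives $\log u\in W^{1,n}_{loc}$. It also applies at unit scale far out in the end, where $\|u\|_{L^2(B_1(z))}\ge c$. Summing the $n$-th powers of its estimate over a cover with bounded overlap gives $\nabla\log u\in L^n(N)$.

The set $\{u<\frac12\}$ has finite measure, and $|\nabla\log u|\le2|\nabla u|$ elsewhere. So $\nabla\log u\in L^2$. Since $u-1\in L^{2^*}$, it follows that $\log u\in\mathcal W$.

Write $\hat g=u^{4/(n-2)}g=e^{2w}g$, with connection tensor $\hat\Gamma\in L^2\cap L^n$ and density $\hat\rho$. Take $g_j$ as in Step 2, and $w_j\in C_c^\infty$ with $w_j\to w$ in $\mathcal W$. The metrics $\hat g_j=e^{2w_j}g_j$ are smooth and Euclidean near infinity, and $\hat\Gamma_j\to\hat\Gamma$ in $L^2\cap L^n$. By (F3), $e^{(n-2)w_j/2}\to u$ in $\mathcal H^+$.

**Step 4: weak Ricci flatness.** From now on assume $\lambda(g)=0$. The map $g\mapsto A$ is a diffeomorphism of positive matrices, since $n\ge3$. For a symmetric tensor $S\in C_c^\infty$ and small $t$, define $g_t$ by $A_t=A+tS$. The quadratic forms $E_{g_t}$ are differentiable in $t$, in norm. Let $\dot E$ be the derivative at $t=0$. Then
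$$E_g(u)=\mathcal R_{\hat\Gamma}[u^2A],\qquad \dot E(u)=\mathcal R_{\hat\Gamma}[u^2S].\tag{9}$$
For the smooth pairs $(g_j,e^{(n-2)w_j/2})$, these are the usual formulas for total scalar curvature and its first variation. Both pass to the limit by (F1), (F3) and the continuity of $\mathcal R$.

Let $u_t$ be the minimizer for $g_t$. Steps 1 and 2, and $E_g(u_t)\ge\lambda(g)=0$, give
$$0\ge E_{g_t}(u_t)\ge E_{g_t}(u_t)-E_g(u_t)=t\dot E(u)+o(t).$$
Hence $\mathcal R_{\hat\Gamma}[u^2S]=0$. Replace $S$ by $e^{-(n-2)w_j}S$ and let $j\to\infty$. By (F3), $\mathcal R_{\hat\Gamma}[S]=0$.

Thus $\mathcal R_{\hat\Gamma}$ vanishes on the closure $\mathcal S_0$ of $C_c^\infty$ in $\mathcal S$. This closure contains all products of an element of $\mathcal H$ with an element of $\mathcal H^+$.

Put $e_\alpha=(1-\chi)\partial/\partial z^\alpha$, and let $Z^\alpha\in e_\alpha+\mathcal H$ be any vector fields. Since $uA-b^{-1}\in\mathcal H$, both $u^2A$ and $\sum_\alpha Z^\alpha\otimes Z^\alpha$ lie in $b^{-1}+\mathcal S_0$. So (9) gives
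$$\mathcal R_{\hat\Gamma}\Big[\sum_\alpha Z^\alpha\otimes Z^\alpha\Big]=E_g(u)=0.\tag{10}$$

**Step 5: a parallel frame.** Let $x_j^\alpha\in(1-\chi)z^\alpha+\mathcal H$ be harmonic for $\hat g_j$. Since $\hat g_j$ is Euclidean near infinity, $\partial^m(x_j^\alpha-z^\alpha)=O(|z|^{2-n-m})$. The boundary term in the integrated Bochner formula therefore vanishes. With all quantities taken for $\hat g_j$,
$$\int\Big(|\operatorname{Hess}x_j^\alpha|^2+\mathrm{Ric}(\operatorname{grad}x_j^\alpha,\operatorname{grad}x_j^\alpha)\Big)d\mu_{\hat g_j}=0.\tag{11}$$

Put $Z_j^\alpha=\hat\rho_j^{1/2}\operatorname{grad}_{\hat g_j}x_j^\alpha\in e_\alpha+\mathcal H$. Define
$$(DZ)_i^k=\hat\rho^{1/2}\,\hat\nabla_i(\hat\rho^{-1/2}Z)^k=\nabla_iZ^k+\hat\Gamma^k_{il}Z^l-\tfrac12\hat\Gamma^l_{li}Z^k,$$
and define $D_j$ likewise. Let $t_j\ge c>0$ be the $\mathcal H^+$ norm of the tuple $(Z_j^\alpha)_\alpha$. The norm of a $(1,1)$-tensor is conformally invariant. So (10) and (11) give
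$$c\sum_\alpha\|D_jZ_j^\alpha\|_2^2\le\big(\mathcal R_{\hat\Gamma}-\mathcal R_{\hat\Gamma_j}\big)\Big[\sum_\alpha Z_j^\alpha\otimes Z_j^\alpha\Big]=o(t_j^2).$$

Pass to a subsequence with $1/t_j\to s\ge0$ and $Z_j^\alpha/t_j\rightharpoonup W^\alpha\in se_\alpha+\mathcal H$. By (F1), the zeroth-order terms of $D_jZ_j^\alpha/t_j$ converge strongly in $L^2$. The gradients must then converge strongly too. Hence $(W^\alpha)_\alpha\ne0$ and $DW^\alpha=0$.

By the product rule in $W^{1,1}_{loc}$, which (F3) justifies, the functions
$$\hat\rho^{-1}\hat g(W^\alpha,W^\beta)=u^{-2}\rho^{-1}g(W^\alpha,W^\beta)$$
are constant. Since $u-1$, $g-b$ and $W^\alpha-se_\alpha$ lie in $L^{2^*}$, the constants are $s^2\delta^{\alpha\beta}$. Therefore $s>0$, and $Z_j^\alpha\to Z^\alpha:=W^\alpha/s$ in $\mathcal H^+$.

The exact forms $dx_j^\alpha$ converge in $L^1_{loc}$ to $\hat\rho^{-1/2}\hat g(Z^\alpha,\cdot)$. The limits are thus differentials $dx^\alpha$, and they are $\hat g$-orthonormal. In other words, $x^*\delta=\hat g$.

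**Step 6: $x$ is a homeomorphism.** The forms
$$\vartheta^\alpha=e^{-w}dx^\alpha=u^{-1}\rho^{-1/2}g(Z^\alpha,\cdot)$$
are $g$-orthonormal, hence bounded, and they lie in $W^{1,1}_{loc}$. In a chart, $\det\vartheta/\sqrt{\det g}$ is a $W^{1,1}_{loc}$ function with values $\pm1$, so it is locally constant. This orients $N$ and makes $x$ quasiregular.

On the end, $\vartheta^\alpha-dz^\alpha\in L^{2^*}\cap L^\infty$. By (F3), $dx-dz\in L^q$ for all finite $q\ge2^*$. Morrey's inequality gives $|x-z|=o(|z|)$. So $x$ is proper and has degree $\pm1$.

By Reshetnyak's theorem [Ri, Chapter I], a nonconstant quasiregular map is open and discrete, with positive local index everywhere. The indices over each fibre sum to the degree. Thus each fibre is a single point, and $x$ is a homeomorphism. ∎

## 7. Proof of Theorem A

If $Y(M,g)<Y_n$, Lemma 2 gives a minimizer.

Suppose $Y(M,g)\ge Y_n$. Proposition 4 gives a finite-energy metric $\bar g=\bar v^{4/(n-2)}g$ on $N=M\setminus\{o\}$, and $\bar g$ satisfies (Sob). By Proposition 5 and Theorem 6, $\lambda(\bar g)=0$. Let $\bar u$ be its minimizer, and $x:N\to\mathbb R^n$ the homeomorphism with $x^*\delta=\bar u^{4/(n-2)}\bar g$.

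For $\phi\in C_c^\infty(\mathbb R^n)$, put $\eta=\phi\circ x$ and $J\phi=\bar v\bar u\eta\in H^1(M)$. Formula (3), the Euler–Lagrange equation for $\bar u$, and a change of variables give
$$E_g(J\phi)=E_{\bar g}(\bar u,\bar u\eta^2)+a\int\bar u^2|d\eta|^2_{\bar g}\,d\mu_{\bar g}=a\int_{\mathbb R^n}|d\phi|^2,\qquad \|J\phi\|_g=\|\phi\|_{2^*}.$$
Since $\|\cdot\|_{H^1}^2\le C(E_g+\|\cdot\|_g^2)$, the map $J$ and these identities extend to $\mathcal H(\mathbb R^n)$.

The function $u=J(\Omega_1^{(n-2)/2})$ has Yamabe quotient $Y_n$. So $Y(M,g)=Y_n$ and $u$ is a minimizer. The map $\pi\circ x$ extends to a homeomorphism $f:M\to S^n$ with $f^*g_0=u^{4/(n-2)}g$. Since $|df|\le Cu^{2/(n-2)}\in L^n$, we have $f\in W^{1,n}$. This proves part 2.

In either case we may take $u\ge0$ and $\|u\|_g=1$, so that (1) holds with $\sigma=Y:=Y(M,g)$. Lemma 1, with potential $F'=F-Y\rho u^{2^*-2}\in L^{n/2}$, gives $\log u\in W^{1,n}$. This proves part 1. In particular $u\in L^s$ for every $s<\infty$.

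For part 3, first let $g\in W^{1,p}$ with $p>n$. Then $V\in L^p$ and $F'\in L^{p/2}$, so De Giorgi–Moser theory shows that $u$ is continuous and positive. Thus $\nabla u\in L^n$, and
$$\operatorname{div}(aA\nabla u+uV)=V(u)+F'u\in L^{np/(n+p)}\subset W^{-1,p}.$$
As $A$ is continuous, $u\in W^{1,p}$.

If $g\in W^{k,q}$ with $k\ge2$ and $q>n/2$, the previous case applies, and
$$a\Delta_gu=\mathrm{Scal}_g\,u-Yu^{2^*-1}\in L^q.$$
For $2\le j\le k$, the condition $\Delta_gu\in W^{j-2,q}$ implies $u\in W^{j,q}$ [ACR2, Theorem 2.3(ii)]. Induction on $j$ and Sobolev multiplication give $u\in W^{k,q}$. ∎

## 8. Proof of Theorem B

Fix $\zeta\in C_c^\infty(B_1)$ equal to $1$ on $B_{1/2}$, and $\phi\in C_c^\infty(B_{1/2})$ with $\|\phi\|_{2^*}=1$. Put $s=\varepsilon\zeta\sin(Kx_1/\varepsilon)$ and
$$\gamma_\varepsilon=dx_1^2+e^{2s}dx_2^2+e^{-2s}dx_3^2+\sum_{i\ge4}dx_i^2.$$
This metric has Euclidean volume form. Its scalar curvature on $B_{1/2}$ is $-2K^2\cos^2(Kx_1/\varepsilon)$. Hence
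$$E_{\gamma_\varepsilon}(\phi)\to a\|d\phi\|_2^2-K^2\|\phi\|_2^2\qquad(\varepsilon\to0).$$
Fix $K$ and $\bar\varepsilon\le1$ so that $E_{\gamma_\varepsilon}(\phi)\le-1$ for all $\varepsilon\le\bar\varepsilon$.

Start with a smooth metric on $M$ which is Euclidean on a unit coordinate ball centred at $o$. Let $B^j$ be the disjoint balls with centres $p_j=(2^{-j},0,\dots,0)$ and radii $r_j=8^{-j}$. On $B^j$, replace the coefficients of the metric by those of $\gamma_{\varepsilon_j}$, evaluated at $(x-p_j)/r_j$. For $k\ge1$, the resulting metric $g$ satisfies
$$\|g-\delta\|_{L^\infty(B^j)}\le C\varepsilon_j,\qquad \|\partial^kg\|_{L^q(B^j)}\le C_k\varepsilon_j^{1-k}r_j^{n/q-k},\qquad [g]_{C^{0,\alpha}(B^j)}\le C\varepsilon_j^{1-\alpha}r_j^{-\alpha}.$$
The choice $\varepsilon_j=\bar\varepsilon/j$ gives (i), and $\varepsilon_j=\bar\varepsilon r_j^{\,j}$ gives (ii).

Rescaling $\phi$ gives $\phi_j\in C_c^\infty(B^j)$ with $\|\phi_j\|_g=1$ and $E_g(\phi_j)\le-1$. The Yamabe quotient of $\phi_1+\dots+\phi_m$ is at most $-m^{2/n}$. So $Y(M,g)=-\infty$.

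Suppose a nonzero $u\ge0$ in $H^1(M)$ solved (1) away from $o$. By the local regularity argument of §7, it would be smooth and positive there. Testing with $\phi_j^2/u$ gives
$$-1\ge E_g(\phi_j)\ge\sigma\int u^{2^*-2}\phi_j^2\,d\mu_g\ge-|\sigma|\Big(\int_{B^j}u^{2^*}d\mu_g\Big)^{2/n}.$$
The right side tends to zero, a contradiction. ∎
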